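\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\RR{\mathbb R}
\def\CC{\mathbb C}
\def\DD{\mathbb D}
\def\cE{\mathcal E}
\def\cO{\mathcal O}
\def\cV{\mathcal V}
\def\cD{\mathcal D}
\def\eps{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Convergence of the Ginzburg--Landau Flow on the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the time-dependent magnetic Ginzburg--Landau equations on the plane. For type I and for self-dual coupling, we show that every solution of finite energy converges to a single static solution.
\end{abstract}

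\maketitle

\section{Introduction}

Suppose $u=(A,\phi)$ consists of a magnetic potential $A:\RR^2\to\RR^2$ and an order parameter $\phi:\RR^2\to\CC$. Write $D=\nabla-iA$ and $B=\curl A=\partial_1A_2-\partial_2A_1$. The Ginzburg--Landau energy with coupling $\lambda>0$ is
$$E(u)=\int_{\RR^2}e(u),\qquad e(u)=\frac12\Big(|D\phi|^2+B^2+\frac\lambda4(1-|\phi|^2)^2\Big).$$
Its smooth critical points of finite energy, which we call static solutions, describe magnetic vortices. The regimes $\lambda<1$, $\lambda=1$ and $\lambda>1$ are known as type I, self-dual and type II. Taubes \cite{T1,T2} classified the static solutions for $\lambda=1$. Radially symmetric solutions of each degree exist for all $\lambda$ \cite{BC}, and their stability was determined by Gustafson and Sigal \cite{GS1}. Vortices are expected to bind in the type I regime and to separate in the type II regime; see the book of Jaffe and Taubes \cite{JT}. For $\lambda<1$, however, we know of no classification of the static solutions, and they may be degenerate.

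The relaxation of a superconductor is governed by the time-dependent Ginzburg--Landau equations. In the temporal gauge they read
\begin{equation}\label{flow}
\sigma\,\partial_tA=-\curl^*B+\im(\bar\phi D\phi),\qquad
\mu\,\partial_t\phi=D\cdot D\phi+\frac\lambda2(1-|\phi|^2)\phi,
\end{equation}
where $\sigma>0$, $\re\mu>0$ and $\curl^*h=(\partial_2h,-\partial_1h)$. For $\sigma=\mu=1$ this is the gradient flow of $E$. By a \emph{finite energy solution} we mean a smooth solution on $\RR^2\times[0,\infty)$ whose energy is bounded on bounded time intervals.

On bounded domains, convergence as $t\to\infty$ was obtained by Lin and Du \cite{LD} and by Feireisl and Tak\'a\v c \cite{FT}. On the plane, a solution might instead break into clusters of vortices that drift apart. Demoulini and Stuart \cite{DS} proved global existence for the gradient flow, and convergence for $\lambda=1$ when the energy is close to its topological minimum. Gustafson \cite{G} proved dynamic stability of the stable symmetric vortices, and Gustafson and Sigal \cite{GS2} derived the law of motion of widely separated vortices. These results on long time behavior all start near special configurations. To our knowledge, convergence for general data has remained open for every $\lambda\le1$.

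A comparable loss of compactness has been overcome in conformal geometry. Brendle \cite{Br} proved convergence of the Yamabe flow for arbitrary energy, and Ho, Sheng and Wang \cite{HSW} carried his method over to the CR Yamabe flow. Since bubbles interact attractively, an inequality of \L ojasiewicz type survives the bubbling in a one-sided form, and it forces the trajectory to have finite length. We use this idea to prove the following.

\begin{theorem}\label{main}
Suppose that $0<\lambda<1$, or that $\lambda=\sigma=\mu=1$. Let $u(t)$ be any finite energy solution of \eqref{flow}. Then there are constants $C,p>0$ and a configuration $u_\infty$, gauge equivalent to a static solution and of the same degree as $u(0)$, such that
$$\|u(t)-u_\infty\|_{L^2(\RR^2)}\le Ct^{-p}\quad\text{for }t\ge1.$$
Moreover, $D\phi$, $B$ and $1-|\phi|^2$ converge in $L^2(\RR^2)$ to the corresponding quantities of $u_\infty$. In particular, no energy escapes to infinity.
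\end{theorem}

There is no assumption of smallness, symmetry, nondegeneracy or rate of decay. For $\lambda=1$ the limit is one of the multivortices of Taubes, so all vortex--antivortex pairs annihilate and the energy tends to $\pi|N|$, where $N$ is the degree. For $\lambda<1$ we do not identify the limit further. For $\lambda>1$, distant vortices of degree one repel each other \cite{GS2}, so the theorem should not be expected to hold, and we do not treat that case.

The proof also has a static consequence. Let $E_N$ be the infimum of $E$ over the class $\mathcal C_N$ of smooth configurations of degree $N$ for which $e(u)$ has compact support.

\begin{cor}\label{cor}
If $0<\lambda<1$, then for every integer $N$ there is a static solution of degree $N$ with energy $E_N$.
\end{cor}

For large $\lambda$ and $|N|\ge2$, by contrast, Rivi\`ere \cite{Ri} showed that no minimizer exists.

Our argument follows the plan of \cite{Br,HSW}. Along a sequence of times, the solution splits into static solutions $U_1,\dots,U_k$ whose minimal distance $R$ tends to infinity. We isolate the $i$-th cluster by keeping the solution on a large disc and solving the static equations exactly outside it. The \L ojasiewicz--Simon inequality at $U_i$ applies to the result, with an error of about $e^{-(1+\gamma)\sqrt\lambda R}$ for some $\gamma>0$. We then reassemble the pieces, using the \emph{maximum} of the tails of $1-|\phi|$. This gains about $e^{-\sqrt\lambda R}$, while truncating the magnetic tails costs only about $e^{-R}$. So the gain wins when $\lambda<1$, and the strict inequality $|\phi|<1$ plays the part of the positive mass theorem. This surgery replaces the finite dimensional reduction and the test function estimates of \cite{Br,HSW}. For $\lambda=1$ we exclude splitting by a virial identity, which is a parabolic form of the argument in \cite{T2}.

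Comparison of energies through maxima and minima is a classical device, and our weighted estimates are of Agmon type \cite{Ag}. The closest work in spirit on an unbounded domain is that of Restrepo \cite{Re}, who excluded multi-bump limits for a class of scalar semilinear parabolic equations.

Section \ref{s2} fixes notation and studies the energy near the vacuum, and section \ref{s3} collects the properties of the flow. In section \ref{s4} we deduce Theorem \ref{main} from Proposition \ref{key}. The surgery is performed in section \ref{s5}. Section \ref{s6} contains the proofs of Proposition \ref{key} and Corollary \ref{cor}. Appendix \ref{AA} treats the exterior problem and the inequality at one static solution, and Appendix \ref{AB} proves the compactness statements.

\section{Preliminaries and Notations}\label{s2}

From now on $0<\lambda\le1$. We write $\DD_r(x)$ for a disc, $\DD_r=\DD_r(0)$, and $\|\cdot\|_q$ for the $L^q$ norm. The energy is invariant under the gauge transformations $(A,\phi)\mapsto(A+\nabla\chi,e^{i\chi}\phi)$. Its first variation is
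\begin{equation}\label{var}
E'(u)[\alpha,\psi]=\int\re\big(\overline{D\phi}\cdot(D\psi-i\alpha\phi)\big)+B\curl\alpha-\frac\lambda2(1-|\phi|^2)\re(\bar\phi\psi),
\end{equation}
and its $L^2$ gradient $G(u)=(G_A,G_\phi)$ is
$$G_A=\curl^*B-\im(\bar\phi D\phi),\qquad G_\phi=-D\cdot D\phi-\frac\lambda2(1-|\phi|^2)\phi .$$
We also use the gauge invariant norm
$$\|E'(u)\|_*=\sup\big\{E'(u)[\alpha,\psi]:\|\alpha\|_{H^1}+\|\psi\|_2+\|D\psi\|_2\le1\big\}.$$

Where $\phi\ne0$, write $\phi=(1-f)e^{i\theta}$ with $f=1-|\phi|$, and put $a=A-\nabla\theta$. The pair $v=(f,a)$ is single valued and gauge invariant. We call it the \emph{unitary form} of $u$. On an open set $\cO$ where $\phi\neq0$, the energy equals
$$\cE_\cO(v)=\int_\cO\frac12|\nabla f|^2+W(f)+\frac12(\curl a)^2+\frac12(1-f)^2|a|^2,$$
where $W(f)=\frac\lambda8f^2(2-f)^2$. The Euler--Lagrange equations are
\begin{equation}\label{EL}
-\Delta f+\lambda(1-f)\Big(1-\frac f2\Big)f=(1-f)|a|^2,\qquad \curl^*\curl a+(1-f)^2a=0.
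\end{equation}
They are equivalent to $G(u)=0$. Indeed, the one remaining equation is $\dv((1-f)^2a)=0$, which is the divergence of the second.

Let $\cV(\cO)$ be the space of pairs $v=(f,a)$ with
$$\|v\|_\cV^2=\int_\cO|\nabla f|^2+\lambda f^2+(\curl a)^2+|a|^2<\infty,$$
and let $\cV_0(\cO)$ be the closure of $C_c^\infty(\cO)$ in it. For the domains used below, $\cV_0$ consists of the pairs for which $f$ and the tangential part of $a$ vanish on $\partial\cO$. A variation $z=(z_f,z_a)$ of $v$ corresponds to the variation $(z_a,-z_fe^{i\theta})$ of $u$. Hence, for smooth $u$,
\begin{equation}\label{grad}
|\cE'(v)[z]|\le\|G(u)\|_{L^2(\cO)}\|z\|_2\qquad\text{for }z\in\cV_0(\cO).
\end{equation}

Let $0<\eps<\frac12$. We say that $v$, or $u$, is \emph{$\eps$-small} on $\cO$ if $|f|\le\eps$ on $\cO$ and $\|a\|_{L^4(\cO\cap\DD_1(x))}\le\eps$ for every $x$.

\begin{lem}\label{convex}
There is $C_0=C_0(\lambda)$ with the following properties. Let $v\in\cV(\cO)$ be $\eps$-small.\\
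(i) Let $\tilde v\in\cV(\cO)$ be $\eps$-small and $w=v-\tilde v$. If $\omega$ is a bounded Lipschitz function with $\omega w\in\cV_0(\cO)$, then
$$\big(\cE'(v)-\cE'(\tilde v)\big)[\omega^2w]\ge(1-C_0\eps)\|\omega w\|_\cV^2-\int_\cO|\nabla\omega|^2|w|^2.$$
(ii) If $z\in\cV_0(\cO)$ and $|f+z_f|\le\eps$, then
$$\cE_\cO(v+z)\ge\cE_\cO(v)+\cE'(v)[z]+\Big(\frac12-C_0\eps\Big)\|z\|_\cV^2.$$
\end{lem}

\begin{proof}
The Sobolev inequality on unit squares gives
\begin{equation}\label{sob}
\|ah\|_2\le C\eps\|h\|_{H^1}\qquad\text{for }h\in H_0^1(\cO),
\end{equation}
and the same holds for $\tilde a$. Also $W''=\lambda+O(\eps)$ on $[-\eps,\eps]$.

For (i), we use
\begin{align*}
\nabla w_f\cdot\nabla(\omega^2w_f)&=|\nabla(\omega w_f)|^2-|\nabla\omega|^2w_f^2,\\
\curl w_a\,\curl(\omega^2w_a)&=(\curl(\omega w_a))^2-(\nabla\omega\wedge w_a)^2.
\end{align*}
The term $W$ contributes $(\lambda+O(\eps))\omega^2w_f^2$. The term $\frac12(1-f)^2|a|^2$ contributes at least
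$$(1-\eps)^2|\omega w_a|^2-C(|a|+|\tilde a|)|\omega w_f||\omega w_a|,$$
and \eqref{sob} controls the negative part.

For (ii), put $\hat f=f+z_f$. The first order Taylor remainder of $(1-f)^2|a|^2$ is
$$(1-\hat f)^2|z_a|^2+2\big((1-\hat f)^2-(1-f)^2\big)a\cdot z_a+z_f^2|a|^2 .$$
This is at least $(1-\eps)^2|z_a|^2-C|az_f||z_a|$, and we conclude by \eqref{sob} again.
\end{proof}

The next lemma is standard, and its proof is recalled in Appendix \ref{AB}.

\begin{lem}\label{compact}
(i) Let $u_\nu$ be smooth configurations on a disc or on $\RR^2$, with bounded energy and $\|G(u_\nu)\|_2\to0$. Then a subsequence converges to a smooth solution of $G=0$, in $H^2$ and up to gauge, on every relatively compact disc.\\
(ii) For each $\eps$ there is $\eps_1>0$ such that, if $\int_{\DD_2}(e(u)+|G(u)|^2)\le\eps_1$, then $u$ is $\eps$-small on $\DD_1$.
\end{lem}

A static solution is \emph{nontrivial} if its energy is positive. We need the following facts from \cite[Chapter III]{JT}.

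\begin{prop}\label{static}
A nontrivial static solution satisfies $|\phi|<1$ everywhere, and $1-|\phi|^2$, $D\phi$ and $B$ decay exponentially at infinity.
\end{prop}

By Lemma \ref{compact} and elliptic regularity, all derivatives of the unitary form of a static solution are bounded near infinity. By interpolation they decay exponentially as well. There is also an energy gap:
\begin{equation}\label{gap}
E(U)\ge\eps_0>0\quad\text{for every nontrivial static solution }U.
\end{equation}
Indeed, a static solution of small energy is $\eps$-small on $\RR^2$ by Lemma \ref{compact}(ii). It is then trivial by Lemma \ref{convex}(i) with $\tilde v=0$ and $\omega=1$.

\section{The Ginzburg--Landau flow}\label{s3}

Let $u(t)$ be a finite energy solution, and write $e=e(u(t))$. By \eqref{flow}, $|\partial_tu|$ and $|G(u)|$ are pointwise comparable, and
\begin{equation}\label{local}
\partial_te=-\sigma|\partial_tA|^2-\re\mu\,|\partial_t\phi|^2+\dv P,
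\end{equation}
where
$$P=\re(\overline{D\phi}\,\partial_t\phi)+B\,(\partial_tA_2,-\partial_tA_1),\qquad |P|\le\sqrt{2e}\,|\partial_tu|.$$
Testing \eqref{local} with the square of a cut-off function shows that $\partial_tu\in L^2(\RR^2\times[0,T])$ for every $T$. Thus $P\in L^1(\RR^2\times[0,T])$, and we may test \eqref{local} with any bounded Lipschitz weight. In particular, $E(u(t))$ is absolutely continuous and
\begin{equation}\label{diss}
\frac d{dt}E(u(t))\le-c\|G(u(t))\|_2^2.
\end{equation}
We set $E_\infty=\lim_{t\to\infty}E(u(t))$.

The degree of a configuration is $\frac1{2\pi}\int J$, where
$$J=\curl\big(A+\im(\bar\phi D\phi)\big)=(1-|\phi|^2)B+2\im(\overline{D_1\phi}D_2\phi).$$
For static solutions and for elements of $\mathcal C_N$, it is the winding number of $\phi$ on large circles. The flow preserves it, because
$$\partial_tJ=\curl\big((1-|\phi|^2)\partial_tA+2\im(\overline{\partial_t\phi}\,D\phi)\big)$$
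and the vector field on the right belongs to $L^1(\RR^2\times[0,T])$.

For $\sigma=\mu=1$, every $u_0\in\mathcal C_N$ is the initial value of a finite energy solution; see \cite{DS}. We recall the reason, since Corollary \ref{cor} uses this fact. Choose a gauge in which $u_0$ has bounded derivatives and write $u=u_0+(\alpha,\psi)$. After adding the gauge term $(\nabla\dv\alpha,\,i\phi\dv\alpha)$ to \eqref{flow}, we have a semilinear heat system for $(\alpha,\psi)$, locally solvable in every $H^s$ with $s\ge2$. The maximum principle bounds $|\phi|$, and the energy decreases. So $\alpha$ solves a heat equation with a source bounded in $L^2$, and it stays bounded for finite times. Then $\psi$ solves a linear equation with bounded coefficients, and all higher norms stay finite.

In the self-dual case we have an additional estimate. The maximum principle in its first step goes back to \cite{T2}; its parabolic version is used in \cite{PPS}.

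\begin{prop}\label{moment}
If $\lambda=\sigma=\mu=1$, then
$$\sup_{t\ge0}\int_{\RR^2}\min\{|x|^2,t^2\}\,e(u(t))<\infty.$$
\end{prop}

\begin{proof}
\emph{Step 1.} Put $q=\frac12(1-|\phi|^2)$. By \eqref{flow},
$$(\partial_t-\Delta+|\phi|^2)q=|D\phi|^2,\qquad(\partial_t-\Delta+|\phi|^2)B=2\im(\overline{D_1\phi}D_2\phi).$$
Hence $\xi=\pm B-q$ satisfies $(\partial_t-\Delta+|\phi|^2)\xi\le0$. For $h\in H^1$ we have
$$\|h\|_2^2\le\|\phi h\|_2^2+2\|q\|_2\|h\|_4^2\le\|\phi h\|_2^2+C\|h\|_2\|\nabla h\|_2,$$
so $\|h\|_2^2\le C(\|\nabla h\|_2^2+\|\phi h\|_2^2)$ uniformly in $t$. Test the inequality for $\xi$ with $\chi^2\xi_+$ and let the cut-off $\chi$ tend to $1$. This gives $\|\xi_+\|_2\le Ce^{-ct}$. Since $B^2-q^2\le(|B|-q)_+(|B|+|q|)$, we obtain
\begin{equation}\label{disc}
\int(B^2-q^2)_+\le Ce^{-ct}.
\end{equation}

\emph{Step 2.} Let $\rho=\rho_0+t$ with $\rho_0\ge5$, let $\omega=\min\{1,e^{(|x|-\rho)/4}\}$, and put $X(t)=\int\omega^2e$. By \eqref{local} and Young's inequality,
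$$X'\le-Y,\qquad Y=\frac12\int\omega^2|\partial_tu|^2+\frac14\int_{|x|<\rho}\omega^2e .$$
We claim that $X\le CY$ whenever $X\le\eps_2$, for a suitable $\eps_2>0$. This is clear if $Y\ge\eps_2$. Otherwise Lemma \ref{compact}(ii) shows that $u$ is $\eps$-small on $\{|x|>\rho-1\}$, with $C_0\eps\le\frac12$. Apply Lemma \ref{convex}(i) with $\tilde v=0$ and a weight that rises from $0$ at $|x|=\rho-1$ to $1$ at $|x|=\rho$. Together with \eqref{grad}, it gives
$$\int_{|x|>\rho}e\le C\int_{|x|>\rho-1}|G(u)|^2+C\int_{\rho-1<|x|<\rho}e\le CY,$$
and the claim follows. Choosing $\rho_0$ so that $X(0)\le\eps_2$, we conclude that
\begin{equation}\label{outer}
\int_{|x|>\rho}e\le X(t)\le Ce^{-ct}.
\end{equation}

\emph{Step 3.} Let $T_{jk}=\re(\overline{D_j\phi}D_k\phi)+\delta_{jk}(B^2-e)$. A direct computation with \eqref{flow} gives $P=\dv T$. Also $\operatorname{tr}T=B^2-q^2$ and $|T|\le Ce$. Take a smooth function $Z$ that equals $|x|^2$ on $\DD_1$, is at least $1$ outside $\DD_1$, and is constant outside $\DD_2$. Put $\zeta=\rho^2Z(x/\rho)$. On $\DD_\rho$ we have $\partial_t\zeta=0$ and $\nabla^2\zeta=2I$. Elsewhere $|\partial_t\zeta|+|\nabla^2\zeta|\le C\rho$. Therefore
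$$\frac d{dt}\int\zeta e\le\int\big(e\,\partial_t\zeta+\nabla^2\zeta:T\big)\le2\int(B^2-q^2)_++C\rho\int_{|x|>\rho}e .$$
By \eqref{disc} and \eqref{outer}, the right side is integrable in $t$. Since $\zeta\ge\min\{|x|^2,t^2\}$, the proof is complete.
\end{proof}

\section{Proof of the main result assuming Proposition \ref{key}}\label{s4}

In this section $u(t)$ satisfies the hypotheses of Theorem \ref{main}, and $H(t)=E(u(t))-E_\infty\ge0$. Everything rests on the following counterpart of \cite[Proposition 4.1]{HSW}.

\begin{prop}\label{key}
Suppose that $t_\nu\to\infty$ and $\|G(u(t_\nu))\|_2\to0$. Then there are $\gamma\in(0,1)$ and $C$ such that, along a subsequence,
$$H(t_\nu)\le C\|G(u(t_\nu))\|_2^{1+\gamma}.$$
\end{prop}

As in \cite{Br,HSW}, the constants can be made independent of the sequence.

\begin{prop}\label{unif}
There are $\gamma\in(0,1)$, $C$ and $t_0$ such that $H(t)\le C\|G(u(t))\|_2^{1+\gamma}$ for all $t\ge t_0$.
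\end{prop}

\begin{proof}
If not, we find $t_\nu\ge\nu$ with $H(t_\nu)>\nu\|G(u(t_\nu))\|_2^{1+1/\nu}$. Since $H$ is bounded, $\|G(u(t_\nu))\|_2\to0$. For large $\nu$ this contradicts Proposition \ref{key}.
\end{proof}

\begin{prop}\label{length}
There is $p>0$ such that $\int_t^\infty\|\partial_tu\|_2\le Ct^{-p}$ for $t\ge1$.
\end{prop}

\begin{proof}
If $H$ vanishes at some time, then $u$ is constant afterwards. Otherwise, \eqref{diss} and Proposition \ref{unif} give, for almost every $t\ge t_0$,
$$H'\le-cH^{\frac2{1+\gamma}},\qquad -\big(H^{\frac\gamma{1+\gamma}}\big)'\ge c\|G(u)\|_2\ge c\|\partial_tu\|_2 .$$
The first inequality yields $H\le Ct^{-\frac{1+\gamma}{1-\gamma}}$. Integrating the second proves the statement with $p=\frac\gamma{1-\gamma}$.
\end{proof}

By Proposition \ref{length}, there is $u_\infty\in u(0)+L^2$ with $\|u(t)-u_\infty\|_2\le Ct^{-p}$. Testing \eqref{local} with a cut-off gives
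\begin{equation}\label{tight}
\int_{|x|>2s}e(u(t))\le\int_{|x|>s}e(u(0))+\frac Cs\int_0^\infty\|\partial_tu\|_2 ,
\end{equation}
which tends to $0$ as $s\to\infty$, uniformly in $t$.

By \eqref{diss} we can choose $t_\nu\to\infty$ with $\|G(u(t_\nu))\|_2\to0$. By Lemma \ref{compact}, a subsequence converges locally, up to gauge, to a static solution $U$. By \eqref{tight}, $E(U)=E_\infty$. On each disc the potentials converge in $L^2$ both before and after the gauge change. So the gauge functions converge in $H^1$ modulo $2\pi$, along a subsequence. Hence $u_\infty$ is gauge equivalent to $U$, and $E(u_\infty)=E_\infty$.

Finally, $D\phi$, $B$ and $1-|\phi|^2$ are bounded in $L^2$. As $t\to\infty$ they converge, as distributions, to the corresponding quantities of $u_\infty$. Since the energies converge, the convergence is strong in $L^2$. Consequently $J$ converges in $L^1$, and $u_\infty$ has the degree of $u(0)$. Theorem \ref{main} follows.

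\section{Concentration analysis}\label{s5}

This section is independent of the flow. Let $u_\nu$ be smooth configurations on $\RR^2$ with
\begin{equation}\label{PS}
\sup_\nu E(u_\nu)<\infty,\qquad g_\nu:=\|G(u_\nu)\|_2\to0.
\end{equation}
The following concentration-compactness theorem, in the spirit of Lions \cite{Li}, is proved in Appendix \ref{AB}.

\begin{theorem}\label{split}
Along a subsequence, there are an integer $k\ge0$, nontrivial static solutions $U_1,\dots,U_k$ and points $x_{i,\nu}$ with the following properties.\\
(i) $|x_{i,\nu}-x_{j,\nu}|\to\infty$ for $i\ne j$.\\
(ii) On every disc, $u_\nu(x_{i,\nu}+\cdot)\to U_i$ in $H^2$ up to gauge. In particular, $\sum_iE(U_i)\le\liminf E(u_\nu)$.\\
(iii) For every $\eps$ there is $r$ such that, for large $\nu$, $u_\nu$ is $\eps$-small outside $\bigcup_i\DD_r(x_{i,\nu})$.
\end{theorem}

For the rest of the section we assume that $k=1$, or that $k\ge2$ and $\lambda<1$. We drop the index $\nu$ from $x_{i,\nu}$ and from the objects constructed below. Let $R=\min_{i\neq j}|x_i-x_j|$. If $k=1$, all exponential terms involving $R$ are to be read as $0$.

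We fix the constants in the following order. First, let $\gamma\in(0,1)$ be an exponent for which Lemma \ref{LS} holds at each $U_i$. If $k\ge2$, choose positive numbers $\beta,\kappa,\beta'$ with
\begin{equation}\label{exps}
\beta<\sqrt\lambda<\kappa<\beta'<1,\qquad\kappa<(1+\gamma)\beta.
\end{equation}
This is the only point where $\lambda<1$ is used. Next, choose $\eps$ with $C_0\eps\le\frac14$ and, if $k\ge2$, with
\begin{equation}\label{epsc}
(1-C_0\eps)\lambda>\beta^2,\qquad 1-\eps>\beta'.
\end{equation}
Finally, choose a large radius $r$. We require that Theorem \ref{split}(iii) holds, and that $\kappa^2-\kappa/r\ge\lambda$ if $k\ge2$. We also require that the unitary form $V_i$ of $U_i$ is sufficiently small in $(H^2\times H^1)(\{|x|>r-1\})$. This is possible by the decay of $V_i$, and the smallness needed depends only on $\eps$ and the constants of Lemma \ref{ext}.

From now on $\nu$ is large. The constants $c,C>0$ may depend on all these choices, but not on $\nu$. Put
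$$\Omega_i=\{|x-x_i|>r\},\qquad\cD=\bigcap_i\Omega_i,$$
and let $v$ be the unitary form of $u_\nu$ on $\cD$.

\subsection{Isolating one cluster}

Fix $i$ and translate so that $x_i=0$. Let $\eta$ be a smooth cut-off with $\eta=1$ on $\DD_{r+1}$ and support in $\DD_{r+2}$. By Theorem \ref{split}(ii), $\eta v\to\eta V_i$ in $(H^2\times H^1)(\Omega_i)$. So Lemma \ref{ext} provides a solution $v_i=(f_i,a_i)$ of \eqref{EL} on $\Omega_i$ with
$$v_i-\eta v\in\cV_0(\Omega_i).$$
It is bounded in $H^2\times H^1$. By the choice of $r$, both $v_i$ and $V_i$ are $\frac\eps2$-small.

Choose a gauge on $\DD_{r+3}$ in which $u_\nu\to U_i$ in $H^2$. On $\{r-1<|x|<r+3\}$, the difference between the phase of $u_\nu$ and the phase $\theta_i$ of $U_i$ tends to $0$ in $H^2$. After one more gauge change, the two phases agree on the annulus $\mathcal A=\{r<|x|<r+2\}$. We still have $u_\nu\to U_i$ in $H^1(\DD_{r+2})$, with uniform convergence of the order parameters. Define
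$$\hat u_i=\begin{cases}u_\nu&\text{on }\DD_r,\\ \big(a_i+\nabla\theta_i,\,(1-f_i)e^{i\theta_i}\big)&\text{on }\Omega_i.\end{cases}$$
The order parameter and the tangential part of the potential have no jump across $\partial\DD_r$. Hence
\begin{equation}\label{add}
E(\hat u_i)=\int_{\DD_r(x_i)}e(u_\nu)+\cE_{\Omega_i}(v_i).
\end{equation}

\begin{prop}\label{close}
We have $v_i\to V_i$ in $\cV(\Omega_i)$, and $f_i$ converges uniformly. In particular, Lemma \ref{LS} at $U_i$ applies to $\hat u_i$.
\end{prop}

\begin{proof}
Let $\tilde v=V_i+\eta(v-V_i)$. Then $\tilde v\to V_i$ in $H^2\times H^1$. So $\tilde v$ is $\eps$-small, and $\cE'(\tilde v)\to0$ in the dual of $\cV_0(\Omega_i)$. Since $v_i-\tilde v\in\cV_0(\Omega_i)$ and $\cE'(v_i)=0$, Lemma \ref{convex}(i) with $\omega=1$ gives $\|v_i-\tilde v\|_\cV\to0$. Interpolation with the $H^2$ bound gives the uniform convergence.

On $\Omega_i$, the difference $\hat u_i-U_i$ has the components of $v_i-V_i$, up to the factor $-e^{i\theta_i}$ in the order parameter. Therefore $\hat u_i-U_i\to0$ in the norms of Lemma \ref{LS}.
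\end{proof}

The point of solving the exterior problem exactly is the next estimate. A simple cut-off halfway between the clusters would give only half the exponent.

\begin{prop}\label{resid}
We have $\|E'(\hat u_i)\|_*\le C(g_\nu+e^{-\beta R})$.
\end{prop}

\begin{proof}
Let $w=v-v_i$. We first show that
\begin{equation}\label{agmon}
\|w\|_{\cV(\mathcal A)}\le C(g_\nu+e^{-\beta R}).
\end{equation}
If $k=1$, this follows from \eqref{grad} and Lemma \ref{convex}(i) with $\omega=1$. If $k\ge2$, we work on $\cO=\{r<|x|<R-r\}\subset\cD$ with the weight
$$\omega=e^{-\beta|x|}\min\{1,R-r-|x|\}.$$
Then $\omega w\in\cV_0(\cO)$, and $\|w\|_{L^2(\cO)}\le C$ by the energy bound. Lemma \ref{convex}(i) and \eqref{grad} give
$$(1-C_0\eps)\|\omega w\|_\cV^2\le g_\nu\|\omega w\|_2+\beta^2\|\omega w\|_2^2+Ce^{-2\beta R}.$$
Since $\lambda\|\omega w\|_2^2\le\|\omega w\|_\cV^2$, condition \eqref{epsc} lets us absorb the middle term. This yields \eqref{agmon}.

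Now let $z=(\alpha,\psi)$ be admissible in the definition of $\|E'(\hat u_i)\|_*$. Since $\hat u_i$ solves the static equations on $\Omega_i$, we have $E'(\hat u_i)[(1-\eta)z]=0$. Also $|E'(u_\nu)[\eta z]|\le g_\nu$.

The difference $E'(\hat u_i)[\eta z]-E'(u_\nu)[\eta z]$ is an integral over $\mathcal A$. Remove the common phase $\theta_i$ there. The two configurations become $(a_i,1-f_i)$ and $(a,1-f)$, and $z$ is bounded in $H^1(\mathcal A)$. The fields $a,a_i,\nabla f,\nabla f_i$ are bounded in $L^4(\mathcal A)$. Hence the two values of $D\phi=-\nabla f-i(1-f)a$ are bounded in $L^4(\mathcal A)$, and they differ by $O(\|w\|_{\cV(\mathcal A)})$ in $L^2(\mathcal A)$. By \eqref{var} and H\"older's inequality, the difference is at most $C\|w\|_{\cV(\mathcal A)}$. We conclude by \eqref{agmon}.
\end{proof}

Lemma \ref{LS} and the last two propositions give the following.

\begin{cor}\label{each}
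We have $E(\hat u_i)\le E(U_i)+Cg_\nu^{1+\gamma}+Ce^{-(1+\gamma)\beta R}$.
\end{cor}

\subsection{Reassembling the clusters}

\begin{prop}\label{tails}
If $k\ge2$, then
$$f_i\ge ce^{-\kappa|x-x_i|}\ \text{ on }\Omega_i,\qquad\int_{\Omega_i}e^{2\beta'|x-x_i|}\big(|a_i|^2+(\curl a_i)^2\big)\le C.$$
\end{prop}

\begin{proof}
Let $x_i=0$. By Proposition \ref{static} and Theorem \ref{split}(ii), $f_i=1-|\phi_\nu|\ge c$ on $\partial\Omega_i$. The first equation in \eqref{EL} and the maximum principle give $f_i\ge0$. The same equation then gives $-\Delta f_i+\lambda f_i\ge0$. On $\Omega_i$ we have
$$\Delta e^{-\kappa|x|}=\Big(\kappa^2-\frac\kappa{|x|}\Big)e^{-\kappa|x|}\ge\lambda e^{-\kappa|x|},$$
so the lower bound follows by comparison.

Next, test the second equation in \eqref{EL} with $\omega^2a_i$, where $\omega=(1-\eta)\min\{e^{\beta'|x|},n\}$. We get
$$\int(\curl(\omega a_i))^2+(1-\eps)^2\omega^2|a_i|^2\le\int|\nabla\omega|^2|a_i|^2\le\beta'^2\int\omega^2|a_i|^2+C.$$
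We absorb the first term on the right by \eqref{epsc}, and let $n\to\infty$.
\end{proof}

\begin{prop}\label{glue}
We have
$$E(u_\nu)\le\sum_{i=1}^kE(\hat u_i)+Cg_\nu^2+Ce^{-\beta'R}-ce^{-\kappa R}.$$
\end{prop}

\begin{proof}
Suppose that $v^*=(f^*,a^*)$ satisfies $v^*-v\in\cV_0(\cD)$ and $|f^*|\le\eps$. By Lemma \ref{convex}(ii) and \eqref{grad},
\begin{equation}\label{almost}
\cE_\cD(v)\le\cE_\cD(v^*)+g_\nu\|v^*-v\|_2-\frac14\|v^*-v\|_\cV^2\le\cE_\cD(v^*)+Cg_\nu^2.
\end{equation}
If $k=1$, we take $v^*=v_1$ and conclude by \eqref{add}.

Let $k\ge2$. Let $\chi_i$ be a cut-off with $0\le\chi_i\le1$ and $|\nabla\chi_i|\le2$, equal to $1$ on $\DD_{R/2-1}(x_i)$ and supported in $\DD_{R/2}(x_i)$. On $\cD$ we define
$$f^*=\max_if_i,\qquad a^*=\sum_i\chi_ia_i .$$
On $\partial\Omega_i$ we have $f_i\ge c$. For $j\ne i$, Proposition \ref{close} and the decay of $V_j$ show that $f_j\to0$ uniformly there. Hence $f^*=f_i=f$ on $\partial\Omega_i$. Also $a^*=a_i$ near $\partial\Omega_i$. So $v^*$ is admissible in \eqref{almost}.

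We estimate the two parts of $\cE_\cD(v^*)$ separately. Put $s(h)=\frac12|\nabla h|^2+W(h)\ge0$. Almost everywhere,
$$s(\max\{h_1,h_2\})+s(\min\{h_1,h_2\})=s(h_1)+s(h_2).$$
Number the points so that $|x_1-x_2|=R$. Repeated use of this identity gives
$$s(f^*)\le\sum_is(f_i)-W(\min\{f_1,f_2\}).$$
The midpoint of $x_1$ and $x_2$ has distance at least $R/2$ from every $x_j$, so the unit disc around it lies in $\cD$. On that disc, $\min\{f_1,f_2\}\ge ce^{-\kappa R/2}$ by Proposition \ref{tails}. Therefore
\begin{equation}\label{scalar}
\int_\cD s(f^*)\le\sum_i\int_\cD s(f_i)-ce^{-\kappa R}.
\end{equation}

The $\chi_i$ have disjoint supports, and $(1-f^*)^2\le(1-f_i)^2$ because $f_i\le f^*<1$. Hence
\begin{equation}\label{vector}
\begin{split}
\int_\cD(\curl a^*)^2+(1-f^*)^2|a^*|^2&\le\sum_i\int_\cD(\curl a_i)^2+(1-f_i)^2|a_i|^2\\
&\quad+C\sum_i\int_{|x-x_i|>R/2-1}|a_i|^2+(\curl a_i)^2 .
\end{split}
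\end{equation}
By Proposition \ref{tails}, the last sum is at most $Ce^{-\beta'R}$.

Since $\cD\subset\Omega_i$, inequalities \eqref{scalar} and \eqref{vector} give
$$\cE_\cD(v^*)\le\sum_i\cE_{\Omega_i}(v_i)+Ce^{-\beta'R}-ce^{-\kappa R}.$$
Insert this in \eqref{almost}, add the energy of $u_\nu$ on the discs $\DD_r(x_i)$, and use \eqref{add}.
\end{proof}

\section{Proof of Proposition \ref{key}}\label{s6}

Let $u_\nu$ satisfy \eqref{PS}, and take the subsequence given by Theorem \ref{split}. Assume that $\lambda<1$ or $k\le1$. We claim that, for large $\nu$,
\begin{equation}\label{final}
E(u_\nu)\le\sum_{i=1}^kE(U_i)+Cg_\nu^{1+\gamma}-ce^{-\kappa R},
\end{equation}
where the last term is present only for $k\ge2$.

If $k=0$, then $u_\nu$ is $\eps$-small on $\RR^2$, and \eqref{almost} with $v^*=0$ gives $E(u_\nu)\le Cg_\nu^2$. If $k\ge1$, Corollary \ref{each} and Proposition \ref{glue} give
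$$E(u_\nu)\le\sum_iE(U_i)+Cg_\nu^{1+\gamma}+Ce^{-(1+\gamma)\beta R}+Ce^{-\beta'R}-ce^{-\kappa R}.$$
For $k=1$ this is \eqref{final}. For $k\ge2$ we have $R\to\infty$, and by \eqref{exps} the last term dominates the two before it. So \eqref{final} holds in all cases.

Now take $u_\nu=u(t_\nu)$. If $\lambda=1$, Proposition \ref{moment} shows that each sequence $x_{i,\nu}$ is bounded, since $U_i$ has positive energy. Then $k\le1$ by Theorem \ref{split}(i). Thus \eqref{final} applies under either hypothesis of Theorem \ref{main}. By Theorem \ref{split}(ii), $\sum_iE(U_i)\le E_\infty$. Hence $H(t_\nu)\le Cg_\nu^{1+\gamma}$, which is Proposition \ref{key}. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
The case $N=0$ is trivial, so let $N\ne0$. Multiplying the unitary form of a static solution by a cut-off far out shows that every static solution of degree $N$ has energy at least $E_N$.

Run the gradient flow from each member of a minimizing sequence in $\mathcal C_N$. By Theorem \ref{main}, we obtain static solutions $u_\nu$ of degree $N$ with $E(u_\nu)\to E_N$. They satisfy \eqref{PS} with $g_\nu=0$. If $k\ge2$, then \eqref{final} gives
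$$E(u_\nu)<\sum_iE(U_i)\le E_N,$$
which is impossible. If $k=0$, then $\phi_\nu$ has no zeros, which contradicts $N\neq0$. So $k=1$. By parts (ii) and (iii) of Theorem \ref{split}, $U_1$ has degree $N$ and $E(U_1)\le E_N$.
\end{proof}

\appendix

\section{}\label{AA}

We prove the two lemmas on which the surgery is based.

\begin{lem}\label{ext}
Let $\Omega=\{|x|>r\}$ with $r\ge1$, and let $\mathcal X=(H^2\times H^1)(\Omega)$. There are $\delta,C>0$, independent of $r$, with the following property. If $\|b\|_{\mathcal X}\le\delta$, then \eqref{EL} has a solution $v\in\mathcal X$ with $v-b\in\cV_0(\Omega)$ and $\|v\|_{\mathcal X}\le C\|b\|_{\mathcal X}$.
\end{lem}

\begin{proof}
Write \eqref{EL} as
$$-\Delta f+\lambda f=s_0,\qquad\curl^*\curl a+a=s_1,$$
where $s_0=\lambda f-W'(f)+(1-f)|a|^2$ and $s_1=f(2-f)a$. In two dimensions, $v\mapsto(s_0,s_1)$ is a continuous polynomial map from $\mathcal X$ to $L^2\times H^1$, and it has no constant or linear term.

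Given $(s_0,s_1)\in L^2\times H^1$, the Dirichlet problem for the first equation has a unique solution $f\in H^2$. For the second, let $h\in H^2$ solve
$$-\Delta h+h=\curl s_1\ \text{ in }\Omega,\qquad(s_1-\curl^*h-b_a)\cdot\tau=0\ \text{ on }\partial\Omega,$$
where $\tau$ is the unit tangent. This is a Neumann problem with data in $H^{1/2}$. Then $a=s_1-\curl^*h$ lies in $H^1$ and satisfies $\curl a=h$. So it solves the second equation with the required boundary values.

These constructions are linear in $(s_0,s_1,b)$, and
$$\|(f,a)\|_{\mathcal X}\le C(\|s_0\|_2+\|s_1\|_{H^1}+\|b\|_{\mathcal X}).$$
The constants are uniform, because the circles of radius $r\ge1$ have uniformly bounded geometry. The contraction principle finishes the proof.
\end{proof}

We use the \L ojasiewicz--Simon inequality in the following form \cite{Si,Ch,FM}. Let $F$ be real analytic near the origin of a Hilbert space $\mathcal S$, with $F'(0)=0$ and with $F''(0):\mathcal S\to\mathcal S^*$ Fredholm. Then there are $C$ and $\gamma\in(0,1)$ such that $|F(z)-F(0)|\le C\|F'(z)\|_{\mathcal S^*}^{1+\gamma}$ near the origin.

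\begin{lem}\label{LS}
Let $U=(A_0,\phi_0)$ be a nontrivial static solution, and let $D_0=\nabla-iA_0$. There are $\gamma\in(0,1)$ and $\delta,C>0$ such that
$$|E(u)-E(U)|\le C\|E'(u)\|_*^{1+\gamma}$$
for every $u=U+(\alpha,\psi)$ with $|\psi|\le1$ and $\|\alpha\|_2+\|\curl\alpha\|_2+\|\psi\|_2+\|D_0\psi\|_2\le\delta$.
\end{lem}

\begin{proof}
Let $\mathcal H$ be the Hilbert space of pairs $(\alpha,\psi)$ with $\alpha\in H^1$ and $\psi,D_0\psi\in L^2$. Since $|\nabla|\psi||\le|D_0\psi|$, it embeds in $L^4$. Both sides of the inequality are gauge invariant, and we change the gauge twice.

First apply the gauge transformation $\chi=(1-\Delta)^{-1}\dv\alpha$, for which $\|\chi\|_{H^1}\le\|\alpha\|_2$. The new perturbation is $\alpha'=\alpha+\nabla\chi$, $\psi'=e^{i\chi}(\phi_0+\psi)-\phi_0$. It satisfies $\dv\alpha'=\chi$, $\curl\alpha'=\curl\alpha$ and
$$D_0\psi'=e^{i\chi}\big(D_0\psi+i(\phi_0+\psi)\nabla\chi\big)+(e^{i\chi}-1)D_0\phi_0 .$$
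So its norm in $\mathcal H$ is $O(\delta)$.

Next let
$$\mathcal S=\{(\alpha,\psi)\in\mathcal H:\dv\alpha=\im(\bar\phi_0\psi)\}.$$
The linearization of this constraint along gauge transformations is $\Delta-|\phi_0|^2:H^2\to L^2$. It is invertible, since $|\phi_0|\to1$ at infinity. By the implicit function theorem, a further small gauge transformation in $H^2$ brings the perturbation to a small element of $\mathcal S$.

The function $F(z)=E(U+z)$ is a continuous polynomial on $\mathcal S$, and $F'(0)=0$. Its second variation at $0$ is
\begin{align*}
\int&|D_0\psi-i\alpha\phi_0|^2+(\curl\alpha)^2+\lambda\re(\bar\phi_0\psi)^2\\
&+2\re(-i\psi\,\alpha\cdot\overline{D_0\phi_0})-\frac\lambda2(1-|\phi_0|^2)|\psi|^2 .
\end{align*}
The cross term in the first square is $-2\alpha\cdot\im(\bar\phi_0D_0\psi)$. After integration by parts it becomes $2\dv\alpha\,\im(\bar\phi_0\psi)$, plus a term containing $D_0\phi_0$. On $\mathcal S$ this product equals $(\dv\alpha)^2+\im(\bar\phi_0\psi)^2$. Hence $F''(0)$ is the sum of the coercive form
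$$\int|\nabla\alpha|^2+|\alpha|^2+|D_0\psi|^2+\lambda\re(\bar\phi_0\psi)^2+\im(\bar\phi_0\psi)^2+(1-|\phi_0|^2)|\psi|^2$$
and a form of order zero whose coefficients are bounded by $C(|D_0\phi_0|+1-|\phi_0|^2)$. The latter is compact, by Proposition \ref{static} and Rellich's theorem. So $F''(0)$ is Fredholm.

Finally, $\|F'(z)\|_{\mathcal S^*}\le C\|E'(U+z)\|_*$ for small $z$, by the embedding of $\mathcal H$ in $L^4$. The lemma now follows from the abstract inequality.
\end{proof}

\section{}\label{AB}

\begin{proof}[Proof of Lemma \ref{compact}]
On a disc, choose the Coulomb gauge, in which $\dv A=0$ and $A$ is tangent to the boundary. Then $\|A\|_{H^1}\le C\|B\|_2$. The energy bounds $|\phi|$ in $H^1$, and hence in every $L^q$ with $q<\infty$. So $\phi$ is bounded in $H^1$ too. We have
\begin{align*}
-\Delta A&=G_A+\im(\bar\phi D\phi),\\
-\Delta\phi&=G_\phi-2iA\cdot\nabla\phi-|A|^2\phi+\frac\lambda2(1-|\phi|^2)\phi .
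\end{align*}
The right sides are bounded in $L^{3/2}$. So the sequence is bounded in $W^{2,3/2}_{\rm loc}$, and a subsequence converges in $W^{1,4}_{\rm loc}$. The right sides then converge in $L^2_{\rm loc}$, which gives convergence in $H^2_{\rm loc}$. The limit is smooth by elliptic regularity.

On $\RR^2$, we apply this to the discs $\DD_n$ and take a diagonal subsequence. The limits on different discs differ by harmonic gauge transformations, so they patch to one smooth solution. This proves (i).

If (ii) failed, (i) would give a limit of zero energy on $\DD_{3/2}$. Its unitary form vanishes. Convergence in $H^2$ implies that $f\to0$ uniformly and $a\to0$ in $L^4$ on $\DD_1$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{split}]
Consider all subsequences, and all families of points and nontrivial static solutions, for which (i) and the convergence in (ii) hold. Such a family has $\sum_iE(U_i)\le\liminf E(u_\nu)$, since discs of fixed radius about the $x_{i,\nu}$ are eventually disjoint. By \eqref{gap}, its size $k$ is bounded. Choose a family with $k$ maximal.

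If (iii) fails for some $\eps$, then along a further subsequence there are points $y_\nu$ with $|y_\nu-x_{i,\nu}|\to\infty$ for all $i$, such that $u_\nu$ is not $\eps$-small on $\DD_2(y_\nu)$. By Lemma \ref{compact}(i), a subsequence of $u_\nu(y_\nu+\cdot)$ converges locally, up to gauge, to a static solution. This limit is nontrivial, since otherwise the unitary forms would tend to $0$ in $L^\infty\times L^4$ on $\DD_2(y_\nu)$. Adding it to the family contradicts the maximality of $k$.
\end{proof}

\end{document}
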